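\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inj}{inj}

\title[Recovering a manifold from curvature along geodesics]
{Recovering a Riemannian manifold from its curvature along unbroken geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

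\begin{document}

\begin{abstract}
Ambrose asked in 1956 whether a complete simply connected Riemannian manifold is
determined by the parallel translates of its curvature tensor along the
geodesics issuing from one point. We prove that it is, in every dimension and
for every smooth metric. Only the Jacobi potentials of the geodesics are needed,
and only up to the first conjugate point. The point may be replaced by a compact
submanifold. The proof rests on a Lipschitz estimate for the difference of two
curvature tensors along broken geodesics in terms of its values along unbroken
ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT} recently recovered a
three-manifold from areas of minimal surfaces in two steps. They first determine
the geometry along each leaf of a minimal foliation. They then glue the leaves,
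by observing that the lapse and the shift of the foliation solve linear equations
on each leaf whose coefficients are already known. This paper takes up the gluing
step for one-dimensional leaves, the geodesics issuing from a point. These leaves
may focus and cross, so that they need not form a foliation. Whether they can
still be glued is an old question of Ambrose.

Throughout, $(M_1,g_1)$ and $(M_2,g_2)$ are complete connected smooth Riemannian
manifolds without boundary, of the same dimension $n\ge2$. Their curvature tensors
are $R_1$ and $R_2$, with the convention
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. The length of a path $\gamma$ is
denoted by $\ell(\gamma)$.

\medskip
\noindent\textbf{Formulation of the curvature data.}
Fix $p\in M_1$, $\wt p\in M_2$ and a linear isometry
$I_p:T_pM_1\to T_{\wt p}M_2$. Let $\gamma:[0,1]\to M_1$ be a broken geodesic with
$\gamma(0)=p$. Its \emph{development} consists of a broken geodesic $\wt\gamma$ in
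$M_2$ and a continuous family of linear isometries
$I(t):T_{\gamma(t)}M_1\to T_{\wt\gamma(t)}M_2$. They are determined by
$\wt\gamma(0)=\wt p$, $I(0)=I_p$ and
\begin{equation}\label{eq:development}
 \wt\gamma'(t)=I(t)\gamma'(t),\qquad \nabla_tI=0.
\end{equation}
Thus each segment of $\wt\gamma$ is the geodesic with the prescribed initial
velocity, and $I$ is carried along by parallel translation in both manifolds. We
define the \emph{curvature defect}
\begin{equation}\label{eq:defect}
 K_\gamma(t)=I(t)^*R_2-R_1,\qquad K_\gamma=K_\gamma(1),
\end{equation}
where $(I^*R_2)(X,Y)Z=I^{-1}R_2(IX,IY)IZ$. The tensor $K_\gamma$ lives at the
endpoint of $\gamma$ and does not depend on the parametrization. Tensors are
measured in the operator norm.

Cartan \cite{Cartan} showed that the vanishing of the defect along short geodesics
from $p$ gives an isometry near $p$. The classical global statement uses broken
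geodesics.

\begin{thmA}[Ambrose \cite{Ambrose}]\label{thm:A}
Let $M_1$ and $M_2$ be simply connected. If $K_\gamma=0$ for every geodesic
$\gamma$ from $p$ with at most one break, then $M_1$ and $M_2$ are isometric.
\end{thmA}

Ambrose asked whether the break can be dispensed with. The affirmative answer is
known as the Ambrose conjecture, see \cite{Hebda94,Itoh,Angulo}.

\begin{conjecture*}[Ambrose's problem]
Let $M_1$ and $M_2$ be simply connected. If $K_\gamma=0$ for every unbroken
geodesic $\gamma$ from $p$, then $M_1$ and $M_2$ are isometric.
\end{conjecture*}

We prove the conjecture under a weaker hypothesis. Call a geodesic from $p$
\emph{stable} if it has no point conjugate to $p$ before its endpoint. We say that
\emph{the Jacobi potentials agree} along a geodesic $\gamma$ if
\begin{equation}\label{eq:jacobi_agree}
 K_\gamma(t)\big(X,\gamma'(t)\big)\gamma'(t)=0
 \qquad\text{for all }t\in[0,1]\text{ and }X\in T_{\gamma(t)}M_1.
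\end{equation}

\begin{thm}[Recovery from the geodesics through one point]\label{thm:main}
Let $M_1$ be simply connected. Assume that the Jacobi potentials agree along every
stable geodesic from $p$. Then there is a Riemannian covering $F:M_1\to M_2$ with
$F(p)=\wt p$ and $dF_p=I_p$. If $M_2$ is simply connected, then $F$ is an isometry.
\end{thm}

The proof applies equally when the leaves issue from a submanifold. Let
$S\subset M_1$ be a compact connected smooth submanifold without boundary, with
$0\le\dim S<n$.

\begin{defi*}[Initial identification]
An \emph{initial identification} along $S$ is a smooth map $f:S\to M_2$ together
with a smooth family of linear isometries $I_q:T_qM_1\to T_{f(q)}M_2$, $q\in S$,
such that
\begin{equation}\label{eq:initial}
 I_qX=df_q(X)\quad\text{and}\quad\nabla_XI=0\qquad\text{for all }X\in T_qS.
\end{equation}
\end{defi*}

By the Gauss and Weingarten formulas, this amounts to an isometric immersion $f$
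and an isometry of normal bundles which preserves the second fundamental form and
the normal connection. A broken geodesic starting at $q\in S$ is developed by
\eqref{eq:development} from the initial value $I_q$. A geodesic from $S$ is called
\emph{stable} if it leaves $S$ orthogonally and has no focal point of $S$ before
its endpoint. Constant geodesics count as stable. For $S=\{p\}$ we recover the
earlier definitions.

\begin{thm}\label{thm:sub}
Let $(f,I)$ be an initial identification along $S$, and assume that
$\pi_1(S)\to\pi_1(M_1)$ is onto. If the Jacobi potentials agree along every stable
geodesic from $S$, then there is a Riemannian covering $F:M_1\to M_2$ with
$F|_S=f$ and $dF_q=I_q$ for all $q\in S$. If $f_*:\pi_1(S)\to\pi_1(M_2)$ is onto,
then $F$ is an isometry.
\end{thm}

Both theorems follow from an estimate which is local in the length of the paths and
needs no topological assumption.

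\begin{thm}\label{thm:estimate}
Let $(f,I)$ be an initial identification along $S$ and let $0<L<L_0$. Every broken
geodesic $\gamma$ from $S$ with $\ell(\gamma)\le L$ satisfies
\begin{equation}\label{eq:main_estimate}
 |K_\gamma|\le C\sup\big\{|K_\beta|:\ \beta\text{ is a stable geodesic from }S,\
 \ell(\beta)<L_0\big\}.
\end{equation}
The constant $C$ depends only on $(M_1,g_1)$, $S$, $L$, $L_0$ and an upper bound
for $|R_2|+|\nabla R_2|$ on the closed $L_0$-neighbourhood of $f(S)$.
\end{thm}

\begin{rmk}\label{rmk:minimizing}
In Theorem \ref{thm:main}, stable geodesics cannot be replaced by minimizing ones.
For $n\ge3$, Weinstein \cite{Weinstein} constructed a metric $g_1$ on $M_1=S^n$ and
a point $p$ such that no minimizing geodesic from $p$ contains a point conjugate to
$p$. Let $D\subset T_pM_1$ be the compact star-shaped set of $v$ for which
$t\mapsto\exp_p(tv)$ minimizes on $[0,1]$. Then $\exp_p^*g_1$ is positive definite
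near $D$. Extend it from a neighbourhood of $D$ to a metric $g_2$ on $M_2=T_pM_1$
which is Euclidean outside a compact set. With $\wt p=0$ and $I_p$ the identity,
the defect vanishes along all minimizing geodesics from $p$. However, $S^n$ does
not cover $\R^n$.
\end{rmk}

We record two consequences. The first says that the metric in a single system of
normal coordinates determines the manifold.

\begin{cor}\label{cor:normal}
Let $M_1$ and $M_2$ be simply connected. Let $\mathcal D\subset T_pM_1$ be the set
of $v$ such that $\exp_p$ is nonsingular at $tv$ for all $t\in[0,1]$. If
\[
 \exp_p^*g_1=(\exp_{\wt p}\circ I_p)^*g_2\quad\text{on }\mathcal D,
\]
then there is an isometry $F:M_1\to M_2$ with $dF_p=I_p$.
\end{cor}

The second carries out both steps of the scheme of \cite{CLLT} with geodesics as
leaves. Let $M_1$ be compact, let $v\in T_pM_1$ be a unit vector and put
$\gamma(t)=\exp_p(tv)$. For large $\lambda$ and each $X\in T_pM_1$, the problem
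\[
 \nabla_t^2u+R_1(u,\gamma')\gamma'=\lambda u\quad\text{on }(0,\infty),
 \qquad u(0)=X,
\]
has a unique square integrable solution. The Dirichlet-to-Neumann map of the leaf is
$\Lambda_{1,v}(\lambda)X=-\nabla_tu(0)$. We define $\Lambda_{2,v}$ on $M_2$ in the
same way.

\begin{cor}\label{cor:DN}
Let $M_1$ and $M_2$ be compact. Assume that
$\Lambda_{2,I_pv}(\lambda)I_p=I_p\Lambda_{1,v}(\lambda)$ for all unit vectors
$v\in T_pM_1$ and all large $\lambda$. Then the universal covers of $M_1$ and $M_2$
are isometric.
\end{cor}

\subsection{Motivation}
The geodesics from $p$ reach every point of $M_1$, and the curvature along them
determines $\exp_p^*g_1$. What these data do not display is which geodesics end at
the same point. Ambrose's problem asks whether this identification can be recovered.
One might try to read it off from the cut locus and the singularities of $\exp_p$.
For smooth metrics, however, the cut locus need not be triangulable
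\cite{GluckSinger}, and there is no finite list of singularities to examine.

The same issue appears in inverse problems, where measurements often give the
geometry along geodesics before they give the manifold. For example, de Hoop,
Holman, Iversen, Lassas and Ursin \cite{dHHILU} recover the curvature along
geodesics, and the metric in normal coordinates, from the shapes of diffracted wave
fronts. By Corollary \ref{cor:normal}, such information about the geodesics through
one point determines the universal cover, whatever caustics are present.

\subsection{Novelty of the results}\label{subsec:novelty}
The closest earlier works are \cite{Hebda87,Hebda94,Itoh,Hebda10,Angulo}. To our
knowledge, the conjecture was open in every dimension $n\ge3$.

\textbf{All dimensions.} Hebda \cite{Hebda87} treated generic metrics on surfaces.
Hebda \cite{Hebda94} and Itoh \cite{Itoh} then independently treated all smooth
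surfaces, by proving that compact parts of the cut locus have finite length. Our
argument does not use the cut locus and is the same for all $n$.

\textbf{No genericity or analyticity.} For analytic metrics the conjecture follows
from the continuation of local isometries \cite[Chapter VI]{KN}. Hebda
\cite{Hebda10} proved it for the generic class of heterogeneous metrics. Angulo
\cite{Angulo} proved it for sutured manifolds, which include a residual set of
metrics in dimension three. We assume only smoothness and completeness.

\textbf{Stable geodesics suffice.} Nothing is assumed beyond the first conjugate
point. Remark \ref{rmk:minimizing} shows that one cannot stop at the cut point.

\textbf{Submanifolds and stability.} The extensions of Theorem \ref{thm:A} in
\cite{Hicks,BH} retain broken geodesics. Theorem \ref{thm:sub} uses only unbroken
normal geodesics, and Theorem \ref{thm:estimate} also applies when the curvatures
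agree only approximately.

\textbf{Method.} Our setup resembles the gluing scheme of \cite{CLLT}: we identify the leaves one
by one, and compare the two lapses and shifts through a linear system on each leaf.
For one-dimensional leaves this system is a form of Cartan's structure equations,
and on stable geodesics it gives Cartan's local theorem. To cross the caustics we
also admit broken leaves, on which the system has the defect as a source term. We
deform a broken leaf to a stable geodesic with the same endpoint, and so bound its
defect by an integral of the defects of other broken leaves. The new point is that
this estimate closes. If the leaves are allowed to become longer by $\eta$, the
deformation costs only a factor $\eta^{-1/2}$, while the integration gains a factor
$\eta$.

Three further tools are borrowed. The finite-dimensional path space is that of Morse
theory \cite[\S16]{Milnor}. Replacing a smooth function by polynomials on small cubes
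is Yomdin's technique \cite{Yomdin,YC}. The weighted norm in Lemma \ref{lem:gronwall}
is adapted from proofs of the Cauchy--Kovalevskaya theorem such as \cite{Walter}.

\section{Polygons and the lapse and shift equations}\label{sec:lapse}

From now on $S$ and an initial identification $(f,I)$ are fixed.

\subsection{Polygons}\label{subsec:polygons}
If $a,b\in M_1$ and $d(a,b)<\inj(a)$, let
$c(a,b,t)=\exp_a(t\exp_a^{-1}b)$, $t\in[0,1]$, be the minimizing segment from $a$ to
$b$. These pairs $(a,b)$ form an open set, on which $c$ and $d(a,b)^2$ are smooth.
For $r\ge1$ we define the manifold of \emph{polygons}
\[
 \Pi_r=\{q=(q_0,\dots,q_r)\in S\times M_1^r:\
 d(q_{i-1},q_i)<\inj(q_{i-1})\text{ for }1\le i\le r\}.
\]
We identify $q$ with the broken geodesic which runs through the side
$c(q_{i-1},q_i,\cdot)$ at constant speed during $[(i-1)/r,i/r]$. Its development,
and hence its defect $K_q$, depend smoothly on $q$. Repeating a vertex, or inserting
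a vertex on a side, does not change $K_q$. Every broken geodesic from $S$ becomes a
polygon after subdivision and reparametrization.

\subsection{The equations along a leaf}
Let $\gamma(s,t)$ be a family of broken geodesics with $\gamma(s,0)\in S$. We assume
that it is continuous, and smooth on each strip $t_{i-1}\le t\le t_i$ of a fixed
partition of $[0,1]$. Let $(\wt\gamma(s,t),I(s,t))$ be the developments. Put
\begin{equation}\label{eq:w_theta}
 T=\p_t\gamma,\qquad V=\p_s\gamma,\qquad
 w=I^{-1}\p_s\wt\gamma-V,\qquad \Theta=I^{-1}\nabla_sI.
\end{equation}
The normal and tangential parts of $V$ are the lapse and the shift of the family of
leaves. Thus $w$ is the difference between the lapses and shifts in the two
manifolds. The endomorphism $\Theta$ is the rate at which the identification $I$
rotates from leaf to leaf.

\begin{prop}\label{prop:lapse_shift}
The fields $w$ and $\Theta$ are continuous in $t$ and vanish at $t=0$. On each strip
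they satisfy
\begin{equation}\label{eq:lapse_shift}
 \nabla_tw=\Theta T,\qquad
 \nabla_t\Theta=(I^*R_2)(T,w)+K_\gamma(t)(T,V).
\end{equation}
Consequently, if $|R_2|\le\kappa$ along $\wt\gamma(s,\cdot)$, then
\begin{equation}\label{eq:w_bound}
 |w(s,1)|+|\Theta(s,1)|\le e^{(1+\kappa)\ell(\gamma(s,\cdot))}
 \int_0^1|K_\gamma(t)|\,|V|\,|T|\,dt.
\end{equation}
\end{prop}

The derivation is in Appendix \ref{app:lapse}.

\section{Recovery of the curvature along stable geodesics}\label{sec:stable}

Before the first focal point the geodesics from $S$ can be glued locally. This gives
the full curvature tensor from the Jacobi potentials.

\begin{prop}\label{prop:stable}
If the Jacobi potentials agree along all stable geodesics from $S$, then
$K_\gamma=0$ for all of these geodesics.
\end{prop}

\begin{proof}
For a vector $v$ in the normal bundle of $S$, let $\gamma_v(t)=\exp(tv)$,
$t\in[0,1]$. Write $e(v)=\gamma_v(1)$, and let $\wt e(v)$ and $I_v$ be the final
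values of the development. Let $\mathcal D$ be the set of $v$ such that $de$ is
nonsingular at $tv$ for all $t\in[0,1]$. This set is open and contains the zero
section, and $\gamma_v$ is stable for $v\in\mathcal D$.

Take a smooth curve $v(s)$ in $\mathcal D$ and apply Proposition
\ref{prop:lapse_shift} to $\gamma(s,t)=\gamma_{v(s)}(t)$. Since $\nabla_tT=0$,
equations \eqref{eq:lapse_shift} and \eqref{eq:jacobi_agree} give
\[
 \nabla_t^2w=(I^*R_2)(T,w)T-K_\gamma(t)(V,T)T=(I^*R_2)(T,w)T.
\]
At $t=0$ we have $w=0$ and $\nabla_tw=\Theta T=0$. Hence $w=0$, which means that
\[
 d\wt e_v=I_v\circ de_v,\qquad v\in\mathcal D.
\]
If $e^{-1}$ is a local inverse of $e$ near $v\in\mathcal D$, then
$\wt e\circ e^{-1}$ is therefore a local isometry, with differential $I_v$ at $e(v)$.
It preserves curvature, so $K_{\gamma_v}=0$. Finally, if $\gamma_v$ is any stable
geodesic, then $tv\in\mathcal D$ for $0\le t<1$, and we let $t\to1$.
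\end{proof}

\section{Short paths in sublevel sets}\label{sec:sublevel}

A component of a sublevel set of a smooth function need not be path connected. We
show that its points can be joined by fairly short paths once the level is raised a
little. The starting point is a known fact about polynomials, see \cite[Chapter 4]{YC}.
Appendix \ref{app:poly} contains a proof.

\begin{lem}\label{lem:poly}
For all integers $m,d\ge1$ there is a constant $B=B(m,d)$ with the following
property. For every real polynomial $P$ on $\R^m$ of degree at most $d$, the set
\[
 X_P=\{y\in[0,1]^m:P(y)\le0\}
\]
has at most $B$ connected components. Any two points of one component are joined by a
path in $X_P$ of length at most $B$.
\end{lem}

\begin{prop}\label{prop:short}
Let $Y$ be a Riemannian manifold without boundary and let $Y_0\subset Y$ be compact.
Let $\mathcal G$ be a family of smooth real functions on $Y$ whose derivatives of
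each order are uniformly bounded on compact sets. For every $\delta>0$ there is
$C>0$ such that the following holds for all $G\in\mathcal G$, $c\in\R$ and
$0<\mu\le1$. If $Z\subset Y_0\cap\{G\le c\}$ is connected, then any two points of $Z$
are joined by a path in $\{G\le c+\mu\}$ of length at most $C\mu^{-\delta}$.
\end{prop}

\begin{proof}
Let $m=\dim Y$ and fix an integer $d\ge1$ with $(m-1)/d\le\delta$. Cover $Y_0$ by
finitely many closed unit cubes, each contained in a coordinate chart. The constants
below do not depend on $G$, $c$, $\mu$ or $Z$.

Divide each unit cube into $\nu^m$ closed cubes $Q$ of side $1/\nu$. Let $P_Q$ be the
Taylor polynomial of $G$ of degree $d$ at a corner of $Q$. Then
$|G-P_Q|\le C'\nu^{-d}$ on $Q$. Choose the least positive integer $\nu$ with
$C'\nu^{-d}\le\mu/2$, so that $\nu\le C''\mu^{-1/d}$. The compact sets
\[
 X_Q=\{y\in Q:P_Q(y)\le c+\mu/2\}
\]
satisfy
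\[
 Z\cap Q\subset X_Q\subset\{G\le c+\mu\}.
\]
Call the connected components of the sets $X_Q$ \emph{cells}. By Lemma \ref{lem:poly},
rescaled to $Q$, there are at most $C\nu^m$ cells in total. Any two points of a cell
are joined within that cell by a path of length at most $C/\nu$.

Let $a,b\in Z$. Consider the cells which can be reached from a cell containing $a$
through a chain of cells in which consecutive members intersect. Their union and the
union of the remaining cells are disjoint closed sets covering $Z$. As $Z$ is
connected, $b$ lies in the first set. A shortest chain from $a$ to $b$ uses each cell
at most once. It yields a path in $\{G\le c+\mu\}$ of length at most
\[
 C\nu^{m-1}\le C\mu^{-(m-1)/d}\le C\mu^{-\delta}.\qedhere
\]
\end{proof}

\section{Recovery of the curvature along broken geodesics}\label{sec:broken}

In this section we prove Theorem \ref{thm:estimate}. Fix $L_0>0$, and let $\kappa$
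bound $|R_2|+|\nabla R_2|$ on the closed $L_0$-neighbourhood of $f(S)$. This
neighbourhood is compact, and it contains the development of every broken geodesic
from $S$ of length at most $L_0$. Let $\eps$ be the supremum on the right-hand side of
\eqref{eq:main_estimate}. For $0\le L\le L_0$ put
\begin{equation}\label{eq:k}
 k(L)=\sup\{|K_\gamma|:\ \gamma\text{ is a broken geodesic from }S,\
 \ell(\gamma)\le L\}.
\end{equation}
The number of breaks is not restricted. The function $k$ is nondecreasing, and it is
bounded because $R_1$ and $R_2$ are bounded on compact sets.

Let $\mathcal B=\{x\in M_1:d(x,S)\le L_0+2\}$. Choose $\rho>0$ and an integer $N\ge2$
such that
\begin{equation}\label{eq:rho}
 \rho<\min_{\mathcal B}\inj,\qquad (L_0+2)/\sqrt N\le\rho.
\end{equation}
All constants in this section depend only on $(M_1,g_1)$, $S$, $L_0$ and $\kappa$.

\subsection{Variation of the defect}
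For polygons with a fixed endpoint $x$, the defects $K_q$ belong to the same vector
space of tensors at $x$. We may therefore differentiate them.

\begin{lem}\label{lem:derivative}
There is a constant $C_1$, independent of $r$, with the following property. Let
$q\in\Pi_r$ have length at most $L_0$ and sides of length at most $\rho$. For every
tangent vector $\dot q$ at $q$ with $\dot q_r=0$,
\begin{equation}\label{eq:derivative}
 |dK_q(\dot q)|\le C_1\max_i|\dot q_i|\int_0^{\ell(q)}k(\tau)\,d\tau.
\end{equation}
\end{lem}

\begin{proof}
Take a smooth curve of polygons with fixed endpoint which passes through $q$ with
velocity $\dot q$ at $s=0$, and use the notation \eqref{eq:w_theta} at $s=0$. The map
$c$ has bounded derivatives on the compact set
$\{a\in\mathcal B,\ d(a,b)\le\rho\}\times[0,1]$. Thus
$|V|\le C_0\max_i|\dot q_i|$ on every side, with $C_0$ independent of $r$.

Let $\tau(t)$ be the length of the part of $q$ traversed by time $t$. This part is
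itself a broken geodesic from $S$, so $|K_q(t)|\le k(\tau(t))$. Since $\tau'=|T|$,
estimate \eqref{eq:w_bound} gives
\begin{equation}\label{eq:w_end}
 |w(1)|+|\Theta(1)|\le C_0e^{(1+\kappa)L_0}\max_i|\dot q_i|
 \int_0^{\ell(q)}k(\tau)\,d\tau.
\end{equation}
At $t=1$ we have $V=0$, so $\p_s\wt\gamma=Iw$ and $\nabla_sI=I\Theta$ there. The
tensor $R_1$ at the endpoint does not depend on $s$. Writing $\widehat R=I^*R_2$, we
obtain for fixed vectors $X,Y,Z$
\begin{align*}
 dK_q(\dot q)(X,Y)Z={}&I^{-1}(\nabla_{Iw}R_2)(IX,IY)IZ-\Theta\widehat R(X,Y)Z\\
 &+\widehat R(\Theta X,Y)Z+\widehat R(X,\Theta Y)Z+\widehat R(X,Y)\Theta Z.
\end{align*}
Hence $|dK_q(\dot q)|\le4\kappa(|w(1)|+|\Theta(1)|)$, and \eqref{eq:derivative}
follows from \eqref{eq:w_end}.
\end{proof}

\subsection{Deformation to a stable geodesic}
Give $Y=S\times M_1^{N-1}$ the product metric. For $x\in M_1$ and
$y=(y_0,\dots,y_{N-1})\in Y$, put $y_N=x$ and
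\[
 E_x(y)=N\sum_{i=1}^Nd(y_{i-1},y_i)^2.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:energy}
 \sum_{i=1}^Nd(y_{i-1},y_i)\le\sqrt{E_x(y)},\qquad
 d(y_{i-1},y_i)\le\sqrt{E_x(y)/N}.
\end{equation}
Suppose that $E_x(y)\le(L_0+2)^2$. Then \eqref{eq:rho} and \eqref{eq:energy} show that
all $y_i$ lie in $\mathcal B$ and that $(y,x)\in\Pi_N$ has sides of length at most
$\rho$. Its energy $\int_0^1|\gamma'|^2dt$ equals $E_x(y)$. In particular, the set of
such pairs $(y,x)$ is compact, and $E_x(y)$ is jointly smooth near it.

Choose a smooth nondecreasing function $\psi$ with $\psi(\tau)=\tau$ for
$\tau\le(L_0+1)^2$ which is constant for $\tau\ge(L_0+2)^2$. Then
$G_x(y)=\psi(E_x(y))$ is smooth on $Y\times M_1$ and constant outside a compact set.
Moreover,
\begin{equation}\label{eq:same_sublevels}
 \{G_x\le c\}=\{E_x\le c\}\qquad\text{for }c\le L_0^2.
\end{equation}
We apply Proposition \ref{prop:short} to $\mathcal G=\{G_x:x\in M_1\}$ with
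$Y_0=S\times\mathcal B^{N-1}$ and $\delta=1/4$. Let $C_2$ be the resulting constant.

\begin{lem}\label{lem:inequality}
Put $A=C_1(L_0+C_2)$. If $L\ge0$, $0<\eta\le1$ and $L+\eta\le L_0$, then
\begin{equation}\label{eq:inequality}
 k(L)\le\eps+A\,\eta^{-1/2}\int_0^{L+\eta}k(\tau)\,d\tau.
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma$ be a broken geodesic from $S$ with length $l\le L$ and endpoint $x$. A
constant path is stable, so we may assume that $l>0$. Parametrize $\gamma$ by arc
length and set $y_i=\gamma(il/N)$.

\emph{Step 1: reduction to $N$ sides.} Subdivide $\gamma$ so that all $y_i$ are
vertices and all sides have length at most $\rho$. For $(i-1)l/N\le s\le il/N$,
consider the polygon with vertices
\[
 y_0,\dots,y_{i-1},\ \gamma(s),\ \text{the vertices of $\gamma$ after }\gamma(s).
\]
Its length is at most $l$. Its sides have length at most $\rho$, because
$l/N\le\rho$. While $s$ runs between two consecutive vertices of $\gamma$, only the
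vertex $\gamma(s)$ moves, and it moves with unit speed. At the finitely many
transition times the two descriptions differ only by repeated vertices. The family
begins at $\gamma$ and ends at $(y,x)$, where $y=(y_0,\dots,y_{N-1})$. Integrating
\eqref{eq:derivative} over $0\le s\le l$ gives
\begin{equation}\label{eq:step1}
 |K_\gamma-K_{(y,x)}|\le C_1L_0\int_0^Lk(\tau)\,d\tau.
\end{equation}
Also $d(y_{i-1},y_i)\le l/N$, so $E_x(y)\le L^2$.

\emph{Step 2: choice of the geodesic.} Let $Z$ be the connected component of $y$ in
the compact set $\{E_x\le L^2\}\subset Y$. Let $y^*$ minimize $E_x$ on the compact set
$Z$. We claim that the polygon $\beta=(y^*,x)$, parametrized on $[0,1]$ as in Section
\ref{subsec:polygons}, is a stable geodesic.

Let $\beta_s$ be a piecewise smooth variation of $\beta$ with $\beta_s(0)\in S$ and
$\beta_s(1)=x$. The points $y(s)=(\beta_s(i/N))_{0\le i<N}$ form a continuous path in
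$Y$ starting at $y^*$, and
\[
 E_x(y(s))\le\int_0^1|\beta_s'|^2dt,
\]
with equality at $s=0$. Suppose that the energy of $\beta_s$ were smaller than that of
$\beta$ for all small $s>0$. Then $y(s)$ would stay in $\{E_x\le L^2\}$, hence in $Z$,
and this would contradict the choice of $y^*$. Therefore the first variation of the
energy vanishes at $\beta$, and the second variation is nonnegative. The first fact
says that $\beta$ is an unbroken geodesic orthogonal to $S$. The second excludes focal
points before the endpoint, by Jacobi's theorem \cite[Chapter 10]{ONeill}. This proves
the claim. Since $\ell(\beta)\le L<L_0$, we conclude that
\begin{equation}\label{eq:step2}
 |K_{(y^*,x)}|\le\eps.
\end{equation}

\emph{Step 3: a short deformation.} Apply Proposition \ref{prop:short} to $G_x$ and
$Z$, with $c=L^2$ and $\mu=\eta^2$. Since $L^2+\eta^2\le L_0^2$, it follows from
\eqref{eq:same_sublevels} that $y$ and $y^*$ are joined by a path in
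$\{E_x\le L^2+\eta^2\}$ of length at most $C_2\eta^{-1/2}$. By \eqref{eq:energy}, the
polygons on this path have length at most $L+\eta$ and sides of length at most $\rho$.
Parametrize the path by arc length. It is then Lipschitz, and integrating
\eqref{eq:derivative} along it gives
\begin{equation}\label{eq:step3}
 |K_{(y,x)}-K_{(y^*,x)}|\le C_1C_2\,\eta^{-1/2}\int_0^{L+\eta}k(\tau)\,d\tau.
\end{equation}
Add \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, use $\eta\le1$, and take
the supremum over $\gamma$.
\end{proof}

\subsection{Closing the estimate}
The integral in \eqref{eq:inequality} extends beyond $L$, so Gr\"onwall's lemma does
not apply directly. A weight which blows up at $L_0$ removes this difficulty.

\begin{lem}\label{lem:gronwall}
Let $k\ge0$ be bounded and measurable on $[0,L_0]$. Assume that it satisfies
\eqref{eq:inequality} whenever $L\ge0$, $0<\eta\le1$ and $L+\eta\le L_0$. Then, with
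$\lambda=\max\{1,(16eA)^2\}$,
\[
 k(L)\le\frac{2L_0^2\,e^{\lambda L}}{(L_0-L)^2}\,\eps,\qquad 0\le L<L_0.
\]
\end{lem}

\begin{proof}
Put $W(L)=e^{\lambda L}(L_0-L)^{-2}$ and $b=\sup_{[0,L_0)}k/W$. Since
$W\ge L_0^{-2}$, the number $b$ is finite. Bounding one factor of $W$ at a time by its
value at the upper limit, we find
\[
 \int_0^{L'}W(\tau)\,d\tau\le\min\{\lambda^{-1},L_0-L'\}\,W(L'),\qquad 0\le L'<L_0.
\]
Given $L<L_0$, choose $\eta=\min\{\lambda^{-1},(L_0-L)/2\}$. Then $\eta\le1$ and
\[
 W(L+\eta)\le4e\,W(L),\qquad \min\{\lambda^{-1},L_0-L-\eta\}\le2\eta.
\]
Hence $\int_0^{L+\eta}k\le8e\,\eta\,b\,W(L)$. Inserting this in \eqref{eq:inequality}
yields
\[
 \frac{k(L)}{W(L)}\le L_0^2\eps+8eA\,\eta^{1/2}\,b
 \le L_0^2\eps+8eA\,\lambda^{-1/2}\,b\le L_0^2\eps+\frac b2.
\]
Taking the supremum over $L$ gives $b\le2L_0^2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
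By Lemma \ref{lem:inequality}, the function \eqref{eq:k} satisfies the hypothesis of
Lemma \ref{lem:gronwall}. The conclusion of that lemma is \eqref{eq:main_estimate}.
\end{proof}

\section{Construction of the isometry}\label{sec:isometry}

Once the defect vanishes on all broken geodesics, the rest is the monodromy argument
behind Theorem \ref{thm:A}. We include it since $S$ need not be a point.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sub}]
Theorem \ref{thm:main} is the case $S=\{p\}$ of Theorem \ref{thm:sub}, so we prove the
latter. By Proposition \ref{prop:stable}, the defect vanishes for all stable geodesics
from $S$. By Theorem \ref{thm:estimate}, with $L_0$ arbitrarily large, it vanishes for
all broken geodesics from $S$.

For $q\in\Pi_r$, let $\wt e(q)\in M_2$ and $I(q)$ be the final values of the
development. The right-hand side of \eqref{eq:w_bound} is now zero for every smooth
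family of polygons. Thus $w(1)=0$, that is,
\begin{equation}\label{eq:de}
 d\wt e_q(\dot q)=I(q)\,\dot q_r\qquad\text{for all }\dot q\in T_q\Pi_r.
\end{equation}
In particular, $\wt e$ is locally constant on each manifold
$\{q\in\Pi_r:q_r=x\}$.

Let $\gamma^0$ and $\gamma^1$ be broken geodesics from $S$ to $x$. Since $S$ is
connected and $\pi_1(S)\to\pi_1(M_1)$ is onto, they are joined by a continuous homotopy
$\gamma^s$ with $\gamma^s(0)\in S$ and $\gamma^s(1)=x$. The injectivity radius has a
positive lower bound on its compact image. We can therefore choose a partition
$0=t_0<\dots<t_r=1$, containing the breaks of $\gamma^0$ and $\gamma^1$, such that
$(\gamma^s(t_0),\dots,\gamma^s(t_r))\in\Pi_r$ for all $s$, and such that these polygons
trace $\gamma^0$ and $\gamma^1$ for $s=0$ and $s=1$. They form a continuous path in
$\{q_r=x\}$. Hence the developments of $\gamma^0$ and $\gamma^1$ end at the same point.
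We call this point $F(x)$.

Moving only the last vertex of a polygon $q$ which ends at $x$, we see that $F$ is
smooth near $x$. By \eqref{eq:de}, $dF_x=I(q)$, so $F$ is a local isometry. Constant
polygons show that $F=f$ and $dF=I$ along $S$. Since $M_1$ is complete and $M_2$ is
connected, $F$ is a Riemannian covering. If $f_*$ is onto, then so is
$F_*:\pi_1(M_1)\to\pi_1(M_2)$, and the covering has one sheet.
\end{proof}

\section{Normal coordinates and Dirichlet-to-Neumann maps}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Put $e=\exp_p$ and $\wt e=\exp_{\wt p}\circ I_p$. On the open star-shaped set
$\mathcal D$, the tensor $e^*g_1=\wt e^{\,*}g_2$ is a Riemannian metric, for which both
$e$ and $\wt e$ are local isometries. Local isometries preserve parallel translation.
Hence, for $v\in\mathcal D$, the family $d\wt e_{tv}\circ(de_{tv})^{-1}$ is parallel
along $t\mapsto e(tv)$. It equals $I_p$ at $t=0$, so it is the family $I(t)$ of the
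development. Local isometries also preserve curvature, so the defect vanishes along
this geodesic. By continuity it vanishes along all stable geodesics, and Theorem
\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DN}]
We use the matrix Borg--Marchenko theorem \cite{GS,GKM}: a bounded continuous Hermitian
matrix potential $Q$ on $[0,\infty)$ is determined by the Weyl matrix $m(z)$ of
$-d^2/dt^2+Q$. Here $m(z)$ sends $u(0)$ to $u'(0)$ for the square integrable solutions
of $-u''+Qu=zu$. It is analytic off the spectrum of the Dirichlet realization.

Fix a unit vector $v\in T_pM_1$. In a parallel orthonormal frame along the geodesic
$\gamma$ with initial velocity $v$, the matrix $-\Lambda_{1,v}(\lambda)$ is
$m(-\lambda)$ for the potential $Q=-R_1(\cdot,\gamma')\gamma'$. The same holds in $M_2$
in the corresponding frame. The two Weyl matrices agree for large negative $z$, and
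therefore everywhere on their common domain. Thus the Jacobi potentials agree along
every geodesic from $p$. This property lifts to the universal covers, to which we apply
Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Derivation of the equations along a leaf}\label{app:lapse}

\begin{proof}[Proof of Proposition \ref{prop:lapse_shift}]
The maps $\gamma$, $\wt\gamma$ and $I$ are continuous and smooth on each closed strip.
Their $s$-derivatives therefore match along the lines $t=t_i$, so $w$ and $\Theta$ are
continuous. At $t=0$ the vector $V$ is tangent to $S$, and \eqref{eq:initial} gives
$w=0$ and $\Theta=0$.

On each strip we have $\p_t\wt\gamma=IT$, $\p_s\wt\gamma=I(V+w)$ and $\nabla_tI=0$.
Both connections are torsion free, so
\[
 I\nabla_t(V+w)=\nabla_t\p_s\wt\gamma=\nabla_s(IT)=I\Theta T+I\nabla_tV.
\]
This is the first equation in \eqref{eq:lapse_shift}. Next, regard $I$ as a section of
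$\operatorname{Hom}(\gamma^*TM_1,\wt\gamma^*TM_2)$. The curvature of this bundle gives
\[
 I\nabla_t\Theta=(\nabla_t\nabla_s-\nabla_s\nabla_t)I
 =R_2\big(IT,I(V+w)\big)\circ I-I\circ R_1(T,V).
\]
Applying $I^{-1}$ and using \eqref{eq:defect}, we obtain the second equation.

Finally, integrate both equations in a parallel orthonormal frame. The function
$h=|w|+|\Theta|$ satisfies
\[
 h(t)\le\int_0^t\big((1+\kappa)h+|K_\gamma|\,|V|\big)|T|\,dt',
\]
and Gr\"onwall's lemma gives \eqref{eq:w_bound}.
\end{proof}

\section{Paths in polynomial sublevel sets}\label{app:poly}

We use two theorems of real algebraic geometry. A compact semialgebraic set is
semialgebraically homeomorphic to a finite simplicial complex
\cite[Theorem 9.2.1]{BCR}. By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, a continuous
semialgebraic map is semialgebraically trivial over each piece of some finite
semialgebraic partition of its target. In particular, the number of connected components
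of its fibres is bounded.

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Let $\mathcal P$ be the finite-dimensional space of polynomials of degree at most $d$.
Apply Hardt's theorem to the projection $\{(P,y):y\in X_P\}\to\mathcal P$, and
triangulate one fibre over each piece. We obtain a finite partition of $\mathcal P$ into
semialgebraic sets $\mathcal P_j$, finite simplicial complexes $\Delta_j$, and continuous
semialgebraic maps $h_j:\mathcal P_j\times\Delta_j\to[0,1]^m$. For $P\in\mathcal P_j$,
the map $h_j(P,\cdot)$ is a homeomorphism onto $X_P$.

This bounds the number of components of $X_P$. It also shows that two points of one
component are joined in $X_P$ by a bounded number of arcs
\[
 t\mapsto h_j\big(P,(1-t)a+tb\big),\qquad t\in[0,1],
\]
where $a$ and $b$ lie in a common simplex of $\Delta_j$. It remains to bound the length
of such an arc.

Let $\phi:[0,1]\to[0,1]$ be one of its coordinates. The level sets $\phi^{-1}(c)$ form a
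semialgebraic family with parameters $(P,a,b,c)$. By Hardt's theorem they have at most
$B'$ components, where $B'$ depends only on $m$ and $d$. For all but countably many $c$
the level set contains no interval, and hence it has at most $B'$ points. For any
partition $t_0<\dots<t_r$ of $[0,1]$, the intermediate value theorem now gives
\[
 \sum_i|\phi(t_i)-\phi(t_{i-1})|\le\int_0^1\#\phi^{-1}(c)\,dc\le B'.
\]
Thus the arc has length at most $mB'$.
\end{proof}

\end{document}
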